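# Carleson's ε² conjecture in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Carleson's ε² conjecture in every dimension and codimension. Up to an $\mathcal H^d$-null set, the tangent points of a closed connected topological $d$-manifold in $\mathbb R^n$ are exactly the points at which its spherical slices deviate from equators by a square-integrable amount. No density, capacity or regularity hypothesis is needed. For curves and surfaces, the deviation may be measured by the Hausdorff distance. For $d\ge2$ we also extend the rectifiability theorem of Fleschler, Tolsa and Villa from codimension one to the sharp range $n\le 2d$.

## 1. Introduction

### Known results

Let $\Gamma\subset\mathbb R^2$ be a Jordan curve. Let $I^\pm$ be the longest arcs of the circle $S(x,r)=\partial B(x,r)$ in its two complementary domains, and put
$$\varepsilon_C(x,r)=r^{-1}\max_\pm|\pi r-\mathcal H^1(I^\pm)|.$$
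Carleson conjectured that, up to zero length, $x$ is a tangent point if and only if $\int_0^1\varepsilon_C(x,r)^2\,dr/r<\infty$. Necessity goes back to Bishop, Carleson, Garnett and Jones [BCGJ].

The conjecture motivated the characterisation of tangents by $\beta$-numbers of Bishop and Jones [BJ], which Hyde and Villa [HV] extended to all dimensions and codimensions. The spherical problem is harder, because the approximating plane may rotate arbitrarily with the radius.

Jaye, Tolsa and Villa [JTV] proved the planar conjecture. Fleschler, Tolsa and Villa [FTV] treated codimension one. They deduced rectifiability from a measure-theoretic coefficient (their Theorem A), and characterised tangents by a spectral coefficient under the capacity density condition (their Theorem B). The later quantitative and Hölder results [Ca, CTV, CET, TW] also concern codimension one. Casey, Tolsa and Villa [CTV, §1.3] single out higher codimension, including the choice of a coefficient, as "a main issue that remains open".

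### New results

Fix $1\le d<n$ and put $m=n-d$. Let $F\subset\mathbb R^n$ be closed and connected, and fix a homomorphism
$$\operatorname{lk}:\widetilde H_{m-1}(\mathbb R^n\setminus F;\mathbb Z/2)\to\mathbb Z/2 .$$
An $(m-1)$-sphere *links* $F$ if it misses $F$ and $\operatorname{lk}$ equals $1$ on its class. The main example is a closed connected topological $d$-manifold, however wildly embedded, with the mod 2 linking number given by Alexander duality. For a hypersurface, a pair of points links $F$ when the points lie on different sides.

A $d$-plane $V\ni x$ determines an *equator* $V\cap S(x,r)$ and a *polar sphere* $V^\perp\cap S(x,r)$. Here $V^\perp$ is the orthogonal $m$-plane through $x$. Call $V$ *admissible* at $(x,r)$ if its polar sphere links $F$. Define
$$\varepsilon(x,r)=\min\Big\{1,\ \inf\sum_i(\rho_i/r)^d\Big\}.$$
The infimum is over admissible $V$ and finite coverings of $F\cap S(x,r)$ by open balls of radii $\rho_i$ centred on the equator. Define also
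$$\varepsilon_\infty(x,r)=\min\Big\{1,\ \inf_{V\text{ admissible}}\ \max_{z\in F\cap S(x,r)}\frac{\operatorname{dist}(z,V)}r\Big\}.$$
Covering the equator by equal balls gives $\varepsilon\le C\varepsilon_\infty$. For $d=1$ we also have $\varepsilon_\infty\le\varepsilon$. For planar Jordan curves both coefficients are comparable to $\varepsilon_C$.

Call $x\in F$ a *tangent point* if some $d$-plane $V\ni x$ is admissible at all small radii and $\operatorname{dist}(z,V)=o(|z-x|)$ as $z\to x$ in $F$. For hypersurfaces this is the two-sided notion used in [JTV, FTV].

**Theorem A.** *Let $1\le d<n$. Outside a set of $\mathcal H^d$-measure zero, $x$ is a tangent point of $F$ if and only if*
$$\int_0^1\varepsilon(x,r)^2\,\frac{dr}r<\infty .$$
*The set of points satisfying this condition is $d$-rectifiable. If $d\le2$, the same statements hold with $\varepsilon_\infty$ in place of $\varepsilon$.*

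For planar Jordan curves this is the theorem of [JTV], which we do not use. The result is new already for Jordan curves in $\mathbb R^3$. For hypersurfaces it needs no capacity density condition, although our coefficient differs from the spectral one of [FTV].

The second theorem uses a weaker coefficient and no topology. Let $\mathcal L$ be any Borel family of round $(m-1)$-spheres. For an orthogonal projection $\pi$ onto a $d$-dimensional subspace, define the *shadow*
$$\operatorname{Sh}_\pi(x,r)=\{q\in\pi(B(x,r)):\ \pi^{-1}(q)\cap S(x,r)\in\mathcal L\}.$$
Write $\omega_d$ for the volume of the unit $d$-ball.

**Theorem B.** *Let $d\ge2$ and $n\le2d$. Suppose that $d$-planes $V(x,r)\ni x$ and numbers $e(x,r)>0$ are Borel functions of $(x,r)$ satisfying*
$$\big|\operatorname{Sh}_\pi(x,r)\,\triangle\,\pi\big(V(x,r)\cap B(x,r)\big)\big|\le\omega_d\,e(x,r)\,r^d\quad\text{for every }\pi.\tag{1}$$
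*Then $\{x:\int_0^1e(x,r)^2\,dr/r<\infty\}$ is $d$-rectifiable. This statement is false whenever $n>2d$.*

For example, let $m=1$ and let $\Omega^\pm$ be disjoint Borel sets. Let $\mathcal L$ consist of the pairs with one point in each set. The coefficient of [FTV] is
$$r^{-d}\inf\mathcal H^d\big((S^+\setminus\Omega^+)\cup(S^-\setminus\Omega^-)\big),$$
where $S^\pm$ range over complementary hemispheres of $S(x,r)$. Projections do not increase $\mathcal H^d$, so (1) holds with $e$ equal to $r$ plus a multiple of this coefficient. Thus Theorem B contains [FTV, Theorem A] for every $d\ge2$.

### Method

Two spheres with different centres must give consistent linking information on their intersection. We turn this into linear estimates for their equatorial planes. For $d\ge2$ the estimate comes from a cross-ratio identity. For $d=1$ it comes from two reflections, which generate a translation.

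In high codimension the equatorial planes could all be perpendicular to the line through the two centres, and then consistency gives no information. Connectedness excludes this in Theorem A, and the dimension restriction makes it harmless in Theorem B.

The substantial external inputs are the Reifenberg theorem of Edelen, Naber and Valtorta [ENV] and Dorronsoro's theorem [Do]. Linking spheres were used as a substitute for two-sidedness by David [Da]. Comparison of planes along the intersection of two spheres appears in [CET], for hypersurfaces under uniform bounds at all points and radii. Our reflections are related to the local symmetry condition of [DS], and stopping at low density is as in [Lé].

Constants may always depend on $n$. Constants depending on a parameter $R\ge10$ are bounded for bounded $R$. We write $|\cdot|$ for Lebesgue measure of the relevant dimension, which is counting measure in dimension zero.

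## 2. A common setting

*Setting B* means the hypotheses of Theorem B.

In *Setting A* we are given $F$. We let $\mathcal L$ be the family of round spheres linking $F$, and put $e(x,r)=\varepsilon(x,r)+r$. Admissibility and finite open coverings persist under small perturbations of $(x,r,V)$. Hence $\varepsilon$ is upper semicontinuous, and a countable dense set of directions suffices in its definition.

We may therefore choose a Borel map $V(x,r)$ with the following property. Whenever $e(x,r)\le1$, the plane $V(x,r)$ is admissible, and $F\cap S(x,r)$ is covered by balls $B_i$ centred on its equator with $\sum\rho_i^d<e(x,r)r^d$.

**Lemma 1.** *In Setting A, suppose $e(x,r)\le1$ and write $V=V(x,r)$.*

*(a) The slice $F\cap S(x,r)$ is nonempty and lies within $e(x,r)^{1/d}r$ of the equator.*

*(b) A round $(m-1)$-sphere in $S(x,r)$ missing $V\cup\bigcup B_i$ links $F$ if and only if the flat disc it bounds meets $V$.*

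*Moreover, (1) holds for all $x$ and $r$.*

*Proof.* The polar sphere bounds in $S(x,r)$ and links $F$, so the slice is nonempty. The rest of (a) is immediate.

Let $X=S(x,r)\setminus(V\cup\bigcup B_i)$. Write a point of $X$ as $x+r(p\cos\phi+q\sin\phi)$, where $p,q$ are unit vectors parallel and orthogonal to $V$ and $0<\phi\le\pi/2$. Its squared distance from an equatorial point $x+rp'$ is $2r^2(1-p\cdot p'\cos\phi)$. As $\phi$ increases, this is either nondecreasing or always at least $2r^2$.

Since $\rho_i<r$, increasing $\phi$ is a deformation retraction of $X$ onto the polar sphere. That sphere links both $F$ and $V$. So the two linking numbers agree on all cycles in $X$, which proves (b).

By (b), the symmetric difference in (1) lies in the projection of the equator and the balls $B_i$. This gives (1) when $e\le1$. When $e>1$, (1) is trivial. ∎

From now on we use only (1) and, in Setting A, connectedness and the properties just listed. These are preserved when the data are translated or rescaled. In both settings put
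$$G=\Big\{x:\int_0^1e(x,r)^2\frac{dr}r<\infty\Big\},\qquad \bar e(x,t)=\frac1t\int_0^te(x,r)\,dr .$$
In Setting A, $G$ is the set in Theorem A. It lies in $F$, because small spheres about a point outside $F$ do not link. All centres considered in Setting A will belong to $F$.

We have $\bar e(x,s)\le(t/s)\bar e(x,t)$ for $s\le t$. By Jensen's inequality and Fubini's theorem,
$$\bar e(x,t)^2\le\int_0^te(x,r)^2\frac{dr}r,\qquad \int_0^t\bar e(x,r)^2\frac{dr}r\le\int_0^te(x,r)^2\frac{dr}r.\tag{2}$$
Up to a constant, the last bound also holds for sums of $\bar e^2$ over a geometric sequence of radii at most $t$.

## 3. Two centres

In this section $|x-y|=1$, $\nu=y-x$, $R\ge10$, and
$$\mathcal E=\int_0^{2R}\big(e(x,r)+e(y,r)\big)\,dr .$$
We use squared radii $u,v\in(0,4R^2]$. Let $\theta(u),\varphi(v)\in[0,\pi/2]$ be the angles that $\nu$ makes with $V(x,\sqrt u)$ and $V(y,\sqrt v)$. Put
$$a(u)=\sqrt u\cos\theta(u),\qquad b(v)=\sqrt v\cos\varphi(v),\qquad h=\frac{1+u-v}2 .$$
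The balls $B(x,\sqrt u)$ and $B(y,\sqrt v)$ have the same intersection with the hyperplane $H=\{z:(z-x)\cdot\nu=h\}$.

If $|h|<a(u)$, let
$$D=V(x,\sqrt u)\cap H\cap B(x,\sqrt u).$$
This is a $(d-1)$-disc of squared radius $u(1-h^2/a(u)^2)$. Its centre has distance $|h|\tan\theta(u)$ from the line $xy$. If $|h|\ge a(u)$, let $D=\emptyset$. Define $D'$ in the same way from $y$, $v$, $1-h$ and $b(v)$. Finally let
$$\Delta(u,v)=\int|\pi D\,\triangle\,\pi D'|\,d\pi .$$
Here the volume is $(d-1)$-dimensional, and $d\pi$ is the invariant probability measure on projections onto $d$-dimensional subspaces containing $\nu$.

**Lemma 2.** $\displaystyle\iint\Delta(u,v)\,du\,dv\le C_R\,\mathcal E.$

*Proof.* Fix $\pi$. Its fibres over $\pi H$ lie in $H$. Hence $\operatorname{Sh}_\pi(x,\sqrt u)$ and $\operatorname{Sh}_\pi(y,\sqrt v)$ have the same intersection $Z$ with $\pi H$. For fixed $u$, (1) and Fubini's theorem give
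$$\int|Z\triangle\pi D|\,dv\le2\omega_du^{d/2}e(x,\sqrt u).$$
The symmetric bound holds for $\int|Z\triangle\pi D'|\,du$. Integrate and add these bounds, and average over $\pi$. ∎

**Lemma 3.** *Suppose $u\ge1$, $a(u)>0$ and $|h|\le a(u)/2$.*

*(a) If $b(v)\le|1-h|$, then $\Delta(u,v)\ge c$.*

*(b) If $b(v)>|1-h|$ and $d\ge2$, then*
$$\big|\,|h|\tan\theta(u)-|1-h|\tan\varphi(v)\,\big|\le C_R\,\Delta(u,v).$$

*The same statements hold with the centres interchanged.*

*Proof.* The radius of $D$ is at least $1/2$. In (a), $D'$ is empty, so $\Delta=\int|\pi D|\,d\pi\ge c$.

In (b), let $p,p'$ be the centres of the discs. By central symmetry,
$$|\pi D|\,|\pi(p-p')|=\Big|\int_{\pi D}(q-\pi p')\,dq-\int_{\pi D'}(q-\pi p')\,dq\Big|\le4R\,|\pi D\triangle\pi D'| .$$
Let $w\perp\nu$ be a unit vector. Since $d\ge2$, both $|\pi D|$ and $|\pi w|$ are positive for almost every $\pi$. By compactness, $\int|\pi D|\,|\pi w|\,d\pi\ge c$, uniformly in $w$ and the direction of $D$. Averaging therefore gives $|p-p'|\le C_R\Delta$. Now compare the distances of $p$ and $p'$ from the line $xy$. ∎

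For $0<\gamma\le10^{-3}$ and $U\ge7$, call the pair $x,y$ *$(\gamma,U)$-transversal* if
$$\big|\{u\in[1,U]:\max(a(u),b(u))\ge\gamma\}\big|\ge\gamma .$$
For a general pair of distinct points, the definition is applied after rescaling their distance to $1$.

**Lemma 4.** *Let $R^2\ge U+3$, and let constants depend on $\gamma$ and $R$.*

*(a) If the pair is $(\gamma,U)$-transversal, then*
$$\big|\{u\in[U+3,2R^2]:\min(a(u),b(u))<2/3\}\big|\le C\mathcal E.$$

*(b) Otherwise, $\int_1^{U-4}a(u)\,du\le C\mathcal E$.*

*Proof.* (a) We may assume that $\mathcal E$ is small. Call $u$ *regular* if $\int(\Delta(u,v)+\Delta(v,u))\,dv\le\Lambda\mathcal E$. By Lemma 2, we can fix $\Lambda$ so that the irregular values have measure less than $\gamma/2$.

Suppose $u\in[1,3R^2]$ is regular and $a(u)\ge\alpha$, where $0<\alpha\le2/3$. If $|v-u-1|\le\alpha$, then $|h|\le\alpha/2$ and $1-h\ge2/3$. Lemma 3(a) shows that
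$$b(v)>2/3\ \text{ on }[u+1-\alpha,\,u+1+\alpha],\ \text{ except on a set of measure }C\mathcal E.\tag{3}$$
The same holds with $a$ and $b$ interchanged.

Transversality gives a regular $u_0\in[1,U]$ with, say, $a(u_0)\ge\gamma$. By (3) there is a regular $u_1\in[1,U+1+\gamma]$ with $b(u_1)>2/3$.

Now use (3) with $\alpha=2/3$. As long as $u_j\le3R^2$, we can choose a regular $u_{j+1}\in[u_j+\frac13,u_j+\frac23]$ at which $a$ and $b$ alternately exceed $2/3$. The intervals $[u_j+\frac13,u_j+\frac53]$ with $j$ odd cover $[U+3,2R^2]$, and so do those with $j$ even. There are $O(R^2)$ of them, so (3) proves (a).

(b) Let $Y=\{v\in[1,U-2]:b(v)\ge2/3\}$ and fix $v\in Y$. For all $u\in[v+\frac13,v+\frac53]$ outside a set of measure $\gamma$, we have $a(u)<\gamma$. For these $u$, Lemma 3(a) with the centres interchanged gives $\Delta(u,v)\ge c$. Hence $|Y|\le C\mathcal E$.

Next suppose $u\in[1,U-4]$ and $|v-u-1|<\min(a(u),2/3)$. By Lemma 3(a), either $v\in Y$ or $\Delta(u,v)\ge c$. The set of such $(u,v)$ therefore has area at most $C\mathcal E$. Since $a(u)\le R$ in this range, (b) follows. ∎

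**Lemma 5.** *In Setting A, the pair is $(10^{-3},7)$-transversal if $\mathcal E$ is sufficiently small.*

*Proof.* Put $\gamma=10^{-3}$ and $h(z)=(z-x)\cdot\nu$, and suppose that the pair is not transversal. Call $u\in[1,7]$ *good* if $a(u),b(u)<\gamma$ and $e(x,\sqrt u),e(y,\sqrt u)\le(\gamma/3)^d$. For small $\mathcal E$, the other values have measure less than $2\gamma$. For good $u$, Lemma 1(a) gives
$$|h|\le2\gamma\ \text{ on }F\cap S(x,\sqrt u),\qquad|1-h|\le2\gamma\ \text{ on }F\cap S(y,\sqrt u).\tag{4}$$

Choose a good $u_0\in[4,5]$ and a point $z_0\in F\cap S(x,\sqrt{u_0})$. Put $v_0=|z_0-y|^2$, so that $|v_0-u_0-1|\le4\gamma$. Choose good $u^\pm$ within $2\gamma$ of $u_0\pm\frac12$, and good $v^-<v_0<v^+$ within $2\gamma$ of $v_0$. Let
$$O=\{z:\ u^-<|z-x|^2<u^+,\ \ v^-<|z-y|^2<v^+\}.$$
On $\overline O$, the quantity $2h(z)=1+|z-x|^2-|z-y|^2$ differs from $|z-x|^2-u_0$ by at most $6\gamma$. So $|h|<1/2$ on $\overline O$, and $|h|>1/5$ where $|z-x|^2=u^\pm$.

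By (4), $\partial O$ misses $F$. But $z_0\in F\cap O$ and $x\in F\setminus O$, which contradicts connectedness. ∎

We now prove the two rigidity estimates.

**Lemma 6.** *Let $d\ge2$ and $R^2\ge U+3$. If the pair is $(\gamma,U)$-transversal, then*
$$\int_{U+3}^{R^2}\Big(\operatorname{dist}\big(y,V(x,\sqrt u)\big)+\operatorname{dist}\big(x,V(y,\sqrt u)\big)\Big)\,du\le C_{\gamma,R}\,\mathcal E .$$

*Proof.* By symmetry it suffices to treat the first term, which equals $\sin\theta(u)$. Let $t=1/12$. By Lemma 4(a), we may restrict to those $u$ with $a(u),a(u+t)\ge2/3$.

Take $v$ with $s=u-v\in[-\frac7{12},-\frac5{12}]$. Let $\Sigma$ be the sum of $\Delta$ over the four pairs
$$(u,v),\quad(u+t,v),\quad(u,v+t),\quad(u+t,v+t).$$
For each of these pairs, $h\in[\frac16,\frac13]$. We claim that $\sin\theta(u)\le C\Sigma$. This is trivial if $\Sigma\ge c$, with $c$ as in Lemma 3(a).

Otherwise Lemma 3(b) applies to all four pairs. With $k(s)=(1+s)/(1-s)$, it gives the following equalities up to errors $O(\Sigma)$:
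$$\tan\varphi(v)=k(s)\tan\theta(u)=k(s+t)\tan\theta(u+t),$$
$$\tan\varphi(v+t)=k(s-t)\tan\theta(u)=k(s)\tan\theta(u+t).$$
Eliminating $\tan\theta(u+t)$ yields
$$\big|k(s)^2-k(s+t)k(s-t)\big|\tan\theta(u)\le C\Sigma .$$
The first factor equals
$$\frac{4|s|t^2}{(1-s)^2\big((1-s)^2-t^2\big)},$$
which is bounded below. This proves the claim. Integrate it in $u$ and $v$, and apply Lemma 2. ∎

**Lemma 7.** *In Setting A with $d=1$, put $\Theta(\rho)=2\rho^{-2}\int_0^\rho\theta(r^2)\,r\,dr$. Then*

*(a) $\Theta(R)\le\dfrac{300}R\,\Theta(10)+C_R\,\mathcal E$;*

*(b) $\big|\{r\le R:\ r\sin\theta(r^2)>5\}\big|\le C_R\,\mathcal E$.*

*Proof.* We may assume that $\mathcal E$ is small. By Lemma 5, Lemma 4(a) then holds with $U=7$.

To a point $(h,t)$ of the upper half-plane associate the $(n-2)$-sphere of radius $t$, centred at $x+h\nu$ and orthogonal to $\nu$. Let $\Omega$ be the set of points whose spheres do not link $F$. Its models, as seen from the two centres, are
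$$\Omega_x=\{|h|\ge a(h^2+t^2)\},\qquad\Omega_y=\{|1-h|\ge b((1-h)^2+t^2)\}.$$
On the semicircle $h^2+t^2=r^2$, the set $\Omega_x$ consists of the two arcs where $t\le r\sin\theta(r^2)$. Thus $|\Omega_x\cap B(0,\rho)|=\rho^2\Theta(\rho)$.

The map sending $z\in\mathbb R^n$ to its coordinates $(h,t)$ is $1$-Lipschitz. So Lemma 1(b) shows that $\Omega$ and $\Omega_x$ differ on this semicircle in length at most $Ce(x,r)r$. The same holds for $\Omega_y$ on semicircles about $(1,0)$. Consequently the three sets agree, up to area $C_R\mathcal E$, in the box $[-R-1,R+1]\times(0,R]$.

The set $\Omega_x$ is invariant under $h\mapsto-h$, and $\Omega_y$ is invariant under $h\mapsto2-h$. Consider the cells $Q_j=[j,j+1]\times(0,R]$ in the box. Each is carried to $Q_0$ by $O(R)$ of these reflections, without leaving the box. Hence $\Omega_x\cap Q_j$ is a copy of $\Omega\cap Q_0$ up to area $C_R\mathcal E$, under an isometry preserving $t$.

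Now consider $Q_0\cap\{t>4\}$. A point of $\Omega_x$ in its left half has $a(h^2+t^2)\le1/2$. A point of $\Omega_y$ in its right half has $b((1-h)^2+t^2)\le1/2$. The arguments of $a$ and $b$ here lie in $[10,2R^2]$. Lemma 4(a) therefore gives
$$|\Omega\cap Q_0\cap\{t>4\}|\le C_R\mathcal E.$$

At most $3R$ cells cover the half-disc of radius $R$. It follows that
$$|\Omega_x\cap B(0,R)|\le3R\,|\Omega_x\cap B(0,10)|+C_R\mathcal E,$$
$$|\Omega_x\cap B(0,R)\cap\{t>4\}|\le C_R\mathcal E .$$
The first inequality is (a). Each radius counted in (b) contributes an arc of length at least $1$ to the set in the second inequality, which proves (b). ∎

## 4. Two geometric consequences

**Lemma 8.** *In Setting A, for every $R\ge10$ there is $\delta_R>0$ with the following property. Let $x_0,\dots,x_d\in F$ have mutual distances at most $2$, with each at distance at least $1/2$ from the affine span of its predecessors. Let $P$ be their affine span, and suppose $\bar e(x_j,16R)\le\delta_R$ for all $j$.*

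*Then $F\cap B(x_0,R)$ lies within distance $12$ of $P$. Moreover, for some $r\in[R,2R]$, the plane $V(x_0,r)$ is admissible and its equator lies within distance $10$ of $P$.*

*Proof.* Call $r\le2R$ *good* if, for every $j$, we have $e(x_j,r)\le(2R)^{-d}$ and the equator of $V(x_j,r)$ lies within distance $10$ of $P$. We claim that the measure of the other radii tends to $0$ with $\delta_R$.

The condition on $e$ is handled by Chebyshev's inequality. For $d=1$, the condition on equators is handled by Lemma 7(b). For $d\ge2$, it is automatic when $r\le10$. For larger $r$, Lemmas 5 and 6 show that, outside a set of small measure, $V(x_j,r)$ passes as close as we wish to all the $x_i$. It is then close to $P$. This proves the claim, and with it the last assertion of the lemma.

At good radii, the slices about each $x_j$ lie within distance $11$ of $P$. The numbers $|z-x_j|$ determine the projection of $z$ onto $P$, through the differences of their squares. Hence they determine $\operatorname{dist}(z,P)$. On $B(x_0,3R)$ this dependence has a modulus of continuity depending only on $R$.

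Suppose $z\in F\cap B(x_0,R)$ and $\operatorname{dist}(z,P)>12$. If $\delta_R$ is small, we can choose good radii $r_j^-<|z-x_j|<r_j^+$ so close together that the closure of
$$O=\{z':r_j^-<|z'-x_j|<r_j^+\text{ for all }j\}$$
has distance greater than $11$ from $P$. Then $\partial O$ misses $F$, while $z\in O$ and $x_0\notin O$. This contradicts connectedness. ∎

**Lemma 9.** *Let $d\ge2$, in either setting. For $0<\kappa<1$ there are constants $A,C$ with the following property. If $\kappa\rho\le|z_j-x|\le\rho$ for $1\le j\le d+1$, then $x,z_1,\dots,z_{d+1}$ lie within distance $C\rho\eta$ of some $d$-plane, where*
$$\eta=\bar e(x,A\rho)+\sum_j\bar e(z_j,A\rho).$$

*Proof.* Take $\rho=1$. All parameters below depend only on $\kappa$ and $n$, and $A$ is chosen larger than every radius used. We may assume that $\eta$ is small.

Suppose first that all the pairs $x,z_j$ are transversal, with such parameters. For a suitable $A_1$, Lemma 6 gives
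$$\int_{A_1}^{2A_1}\sum_j\operatorname{dist}(z_j,V(x,r))\,dr\le C\eta .$$
One of the planes $V(x,r)$ then proves the lemma. By Lemma 5, this settles Setting A.

In Setting B, take $\gamma=10^{-3}$ and $U=4\kappa^{-2}+4$. If no pair $x,z_j$ is $(\gamma,U)$-transversal, Lemma 4(b) gives
$$\int_1^2\sum_j\operatorname{dist}(z_j,V(x,r)^\perp)\,dr\le C\eta .$$
Since $\dim V(x,r)^\perp=m\le d$, the lemma follows again.

It remains to show that if one pair $x,z$ is transversal, then so is every other pair $x,w$, with worse parameters. We use the following observation about three of our points.

(∗) *If $p,p'$ is transversal and $(p''-p)\cdot(p'-p)\ge\kappa^2/2$, then $p,p''$ is transversal, with new parameters.*

Indeed, both $|p'-p|$ and $|p''-p|$ lie in $[\kappa^2/4,2]$. By Lemma 6, $\operatorname{dist}(p',V(p,r))\le\kappa^2/8$ for at least half of the radii in a suitable interval $[A_2,2A_2]$, with $A_2\ge2$. At these radii, the projection of $p''-p$ onto the direction of $V(p,r)$ has length at least $\kappa^2/8$. This proves (∗).

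If $(w-x)\cdot(z-x)\ge\kappa^2/2$, we apply (∗) directly. Otherwise we use the identities
$$(w-x)\cdot(z-x)+(w-z)\cdot(x-z)=|z-x|^2,$$
$$(w-x)\cdot(z-x)+(x-w)\cdot(z-w)=|w-x|^2 .$$
In each, the second term is at least $\kappa^2/2$. Two applications of (∗) show that $z,w$ is transversal, and then that $w,x$ is transversal. ∎

## 5. Rectifiability

For a measure $\mu$, let
$$\beta(x,r)^2=\inf_P\ r^{-d-2}\int_{B(x,r)}\operatorname{dist}(y,P)^2\,d\mu(y),$$
where $P$ ranges over $d$-planes. We use the following case of the Main Theorem in [ENV, §2.1].

**Theorem (Edelen–Naber–Valtorta).** *Let $\mu$ be a finite Borel measure supported in a closed set $E\subset B(0,1)$, and let $r_x\in[0,1]$ for $x\in E$. Suppose that, for some $\lambda>0$,*
$$\mu\Big\{x:\int_{r_x}^2\beta(x,r)^2\frac{dr}r>\lambda\Big\}\le\lambda .$$
*Then there is a closed $E'\subset E$ such that $K=\{x\in E':r_x=0\}$ is closed and $d$-rectifiable, and*
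$$\mathcal H^d(K)+\sum_{x\in E'\setminus K}r_x^d\le C_n,\qquad\mu\Big(E\setminus\Big(K\cup\bigcup_{x\in E'\setminus K}B(x,r_x)\Big)\Big)\le C_n\lambda .$$

Put $c_0=10^{-d}/2$.

**Proposition 10.** *In either setting there are $\delta,N>0$, depending only on $n$, with the following property. Let $\mu$ have support $E\subset\overline B(0,1/10)$, with $E\subset F$ in Setting A. Suppose that*
$$\mu(E)\ge c_0,\qquad\mu(B(z,r))\le r^d\ \text{ for all }z,r,\qquad\int_0^Ne(x,r)^2\frac{dr}r\le\delta^2\ \text{ on }E .$$
*Then there is a closed $d$-rectifiable set $K$ with $\mathcal H^d(K)\le C_n$ and $\mu(K)\ge c_0/2$.*

*Proof.* Fix $0<\lambda<2^{-d}c_0$ with $2C_n\lambda\le c_0/2$. For $x\in E$, let $r_x$ be the supremum of the radii $r\le2$ with $\mu(B(x,r))<\lambda r^d$, or $0$ if there are none. Then $r_x$ is Borel, $r_x\le1/5$, and $\mu(B(x,r_x))\le\lambda r_x^d$.

It suffices to prove that
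$$\int\!\!\int_{r_x}^2\beta(x,r)^2\frac{dr}r\,d\mu(x)\le\lambda^2 .\tag{5}$$
Indeed, Chebyshev's inequality and the quoted theorem then give $\mu(E\setminus K)\le2C_n\lambda$. Below, constants may depend on $\lambda$.

**The case $d\ge2$.** Let $B=B(x,r)$ with $r_x<r\le2$, so that $\mu(B)\ge\lambda r^d$. By the growth bound, the $\kappa r$-neighbourhood of a plane of dimension less than $d$ has measure at most $C\kappa r^d$ in $B$. Fix $\kappa$ so that this is at most $\lambda r^d/4$. Let $A$ be the constant of Lemma 9 for $\kappa/4$.

On at least half of $B$, in $\mu$-measure, the function $\bar e(\cdot,2Ar)^2$ is at most twice its average over $B$. Among these points of $E$ choose $x_0,\dots,x_d$, each at distance at least $\kappa r$ from the span of its predecessors. Let $P$ be their span.

For any $y\in E\cap B$, one of $x_0,x_1$ is at distance at least $\kappa r/2$ from $y$. Apply Lemma 9 with that point as centre. The simplex with vertices $x_0,\dots,x_d,y$ then has $(d+1)$-volume at most
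$$Cr^{d+1}\Big(\bar e(y,2Ar)+\sum_j\bar e(x_j,2Ar)\Big).$$
Its volume is also at least $cr^d\operatorname{dist}(y,P)$. Squaring and integrating gives
$$\beta(x,r)^2\le Cr^{-d}\int_B\bar e(y,2Ar)^2\,d\mu(y).$$
Take $N\ge4A$. By Fubini's theorem, the growth bound and (2), the left side of (5) is at most $C\delta^2$. This proves (5) for small $\delta$.

**The case $d=1$.** We are in Setting A. Fix $x\in E$.

*Step 1: a three-point inequality.* For $y\in E\setminus\{x\}$, let $L_y$ be the line $xy$, and put
$$\Theta_y(\rho)=\frac2{\rho^2}\int_0^\rho\angle(V(x,r),L_y)\,r\,dr,\qquad g(y)=\Theta_y(10|x-y|).$$
Let $w\in E$, $\ell=|x-y|$ and $\sigma=|x-w|/\ell$, and suppose $0<\sigma_0\le\sigma\le1$. The triangle inequality for angles and Lemma 7(a) give
$$g(y)\le\angle(L_y,L_w)+\Theta_w(10\ell)\le\angle(L_y,L_w)+30\sigma g(w)+\mathrm{Err},$$
$$\angle(L_y,L_w)\le\Theta_y(600\ell)+\Theta_w(600\ell)\le\tfrac12g(y)+\tfrac12\sigma g(w)+\mathrm{Err}.$$
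Here $\mathrm{Err}$ is a constant multiple, depending on $\sigma_0$, of the sum in (6) below. Combining the two inequalities,
$$g(y)+\angle(L_y,L_w)\le100\,\sigma g(w)+C_{\sigma_0}\sum_{z\in\{x,y,w\}}\bar e(z,1200\ell).\tag{6}$$

*Step 2: recursion over scales.* Let $\tau=\lambda/400$, $\rho_k=2\tau^k$ and $J=\{k\ge0:\rho_k>r_x\}$. Put
$$\xi_k^2=\bar e(x,1200\rho_k)^2+\rho_k^{-1}\int_{B(x,\rho_k)}\bar e(y,1200\rho_k)^2\,d\mu(y).$$
If $k+1\in J$, the annulus $\{\lambda\rho_{k+1}/2\le|w-x|<\rho_{k+1}\}$ has measure at least $\lambda\rho_{k+1}/2$. Choose a point $w_k\in E$ in it with $\bar e(w_k,1200\rho_k)\le C\xi_k$. Write $L_k=L_{w_k}$ and $g_k=g(w_k)$. If $J$ has a last element $k_*$, a line $L_{k_*}$ through $x$ will be chosen in Step 3.

For $k\in J$ put
$$\beta_k^2=\rho_k^{-3}\int_{B(x,\rho_k)}\operatorname{dist}(y,L_k)^2\,d\mu(y)\le1 .$$
Since $|x-w_{k+1}|/|x-w_k|\le1/200$, inequality (6) gives
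$$g_k+\angle(L_k,L_{k+1})\le\tfrac12g_{k+1}+C(\xi_k+\xi_{k+1})\qquad(k+2\in J).\tag{7}$$

To estimate $\beta_k$, apply (6) with $w=w_k$ to the points $y$ with $\rho_{k+1}\le|y-x|<\rho_k$. On $B(x,\rho_{k+1})$, compare $L_k$ with $L_{k+1}$. This gives
$$\beta_k\le\tau^{3/2}\beta_{k+1}+C\big(\angle(L_k,L_{k+1})+g_k+\xi_k\big)\qquad(k+1\in J).\tag{8}$$

*Step 3: the last scale.* Fix a small $\eta>0$. Suppose that $k_*$ exists, and write $\rho=\rho_{k_*}$. Cover $B(x,\rho)$ by $C\eta^{-n}$ balls of radius $\eta\rho/50$. One of them meets $B(x,\rho)$ in measure at least $c\eta^n\rho$. By the growth bound, it contains two points of $E\cap B(x,\rho)$ whose distance lies between $c'\eta^n\rho$ and $\eta\rho/25$.

Apply Lemma 8 to these two points, after rescaling their distance to $1$, with $R$ large in terms of $\eta$. If $\delta$ is small and $N$ is large in terms of $\eta$, it follows that $F\cap B(x,10\rho)$ lies within distance $\eta\rho$ of a line $L_{k_*}$ through $x$. In particular, $\beta_{k_*}\le\eta$.

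By Lemma 1(a), for $r<10\rho$,
$$r\,\angle(V(x,r),L_{k_*})\le C\big(\eta\rho+r\,e(x,r)\big).$$
If $k_*\ge1$, then $|w_{k_*-1}-x|\ge\lambda\rho/2$, and we conclude that
$$g_{k_*-1}+\angle(L_{k_*-1},L_{k_*})\le C(\eta+\delta).\tag{9}$$

*Step 4: summation.* Iterate (7) and (8). If $J$ is finite, the terminal values are controlled by Step 3. If $J$ is infinite, the remainders tend to zero because $g_k$ and $\beta_k$ are bounded. Convolution with a geometric sequence is bounded on $\ell^2$, so
$$\int_{r_x}^2\beta(x,r)^2\frac{dr}r\le C\sum_{k\in J}\beta_k^2\le C\Big(\eta^2+\delta^2+\sum_{k\ge0}\xi_k^2\Big).$$
Here $C$ does not depend on $\eta$. For $N\ge2400$, Fubini's theorem and (2) give $\int\sum_k\xi_k^2\,d\mu(x)\le C\delta^2$. Choosing first $\eta$, and then $\delta$ and $N$, proves (5). ∎

**Corollary 11.** *In either setting, $G$ is $d$-rectifiable.*

*Proof.* The set $G$ is a countable union of Borel sets $Z$ such that, for some $r_0>0$, we have $\operatorname{diam}Z<r_0$ and $\int_0^{10Nr_0}e^2\,dr/r\le\delta^2$ on $Z$.

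Let $E\subset Z$ be compact, with
$$0<\Lambda:=\sup_{z,r}r^{-d}\mathcal H^d(E\cap B(z,r))<\infty .$$
Choose a ball $B$ of radius at most $r_0$ on which this ratio is at least $\Lambda/2$. Rescale $B$ to $B(0,1/10)$, and apply Proposition 10 to $\Lambda^{-1}\mathcal H^d$ restricted to the image of $E\cap B$.

We find that $E$ meets a rectifiable set in positive measure. We also find that $c_0/2\le C_n/\Lambda$, and so $\mathcal H^d(E)\le Cr_0^d$.

The measure of any Borel subset of $Z$ of positive measure is the supremum of the measures of such compact subsets $E$. This follows from the theorem on subsets of finite measure, the upper density bound [Ma, Theorems 8.13 and 6.2] and inner regularity. Hence $\mathcal H^d(Z)<\infty$, and the purely unrectifiable part of $Z$ is null. ∎

**Proof of Theorem B.** The positive statement is Corollary 11.

Suppose now that $n>2d$, and fix a $d$-dimensional subspace $V_0$. The *axis* of a round $(m-1)$-sphere is the $d$-plane through its centre orthogonal to it. Put a sphere in $\mathcal L$ if its axis meets $V_0^\perp$ in exactly one point $x$, and the open disc it bounds meets $x+V_0$.

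Let $x\in V_0^\perp$. The spheres defining $\operatorname{Sh}_\pi(x,r)$ have axis $x+\operatorname{range}\pi$. If $\operatorname{range}\pi\cap V_0^\perp=\{0\}$, the shadow equals $\pi((x+V_0)\cap B(x,r))$. Otherwise both sets are null.

Thus (1) holds with $V(x,r)=x+V_0$, with $e(x,r)=r$ on $V_0^\perp$, and with $e=1$ elsewhere. Here $G=V_0^\perp$ has dimension $m>d$, so it is not $d$-rectifiable. ∎

## 6. A finite square function gives tangents

We work in Setting A. For integers $R\ge10$ and $j\ge1$, let
$$G_{R,j}=\Big\{y\in G:\int_0^{1/j}e(y,r)^2\frac{dr}r\le\delta_R^2\Big\},$$
with $\delta_R$ as in Lemma 8. By Corollary 11, countably many $C^1$ submanifolds of dimension $d$ cover almost all of $G$. So almost every $x\in G$ lies on such a manifold $M$, and is a density point in $M$ of each set $M\cap G_{R,j}$ that contains it. Fix such an $x$, and let $P$ be the affine tangent plane of $M$ at $x$.

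Given $R$, choose $j$ with $x\in G_{R,j}$. For small $\ell$ we can choose $x_1,\dots,x_d\in M\cap G_{R,j}$ such that, as $\ell\to0$, the vectors $(x_i-x)/\ell$ converge to an orthonormal basis of $P-x$. By (2), Lemma 8 applies at scale $\ell$ to $x,x_1,\dots,x_d$.

Hence, for all small $\ell$, the set $F\cap B(x,R\ell)$ lies within distance $13\ell$ of $P$. As $R$ is arbitrary, $\operatorname{dist}(z,P)=o(|z-x|)$ for $z\in F$.

Lemma 8 also provides arbitrarily small radii at which some admissible plane makes an angle $O(1/R)$ with $P$. Near $x$, the set $F$ lies in a narrow cone about $P$. For large $R$, the polar sphere of such a plane can be deformed outside this cone into any small polar sphere of $P$. So $P$ is admissible at all small radii, and $x$ is a tangent point.

Since $\varepsilon\le C\varepsilon_\infty$, this proves rectifiability and sufficiency in Theorem A for both coefficients.

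## 7. Tangents give a finite square function

**Reduction to a Lipschitz function.** Fix a small $\kappa>0$, depending only on $n$. The tangent points are covered by countably many sets $K\subset F$ of the following kind. In suitable coordinates $\mathbb R^n=\mathbb R^d\times\mathbb R^m$, with first projection $\pi$, there is $r_0\in(0,1)$ such that $\operatorname{diam}K<r_0$ and, for every $x\in K$:

- $F\cap B(x,2r_0)$ lies in the cone of slope $\kappa$ about the horizontal plane through $x$;
- this plane is admissible at all radii less than $r_0$.

Every plane through $x$ of slope $O(\kappa)$ is then admissible at these radii, by deforming its polar sphere.

The set $K$ lies on the graph of a $\kappa$-Lipschitz map $f:\mathbb R^d\to\mathbb R^m$. Put $\psi(p)=2\kappa\operatorname{dist}(p,\pi K)$. The cone conditions give
$$|q-f(p)|\le\psi(p)\quad\text{for }(p,q)\in F\text{ within distance }r_0\text{ of }K.\tag{10}$$

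Let $\Phi=(f,\psi)$, and define
$$\alpha(p,s)^2=\min_{L\text{ affine}}s^{-d-2}\int_{B(p,s)}|\Phi-L|^2 .$$
Dorronsoro's theorem [Do], applied locally to the Lipschitz map $\Phi$, states that for every ball $B\subset\mathbb R^d$,
$$\sum_{s\le4\text{ dyadic}}\int_B\alpha(p,s)^2\,dp<\infty .\tag{11}$$

The minimiser $L_{p,s}$ has slope $O(\kappa)$. Comparing minimisers on nested balls and telescoping gives, for $|p-p_0|\le\rho$,
$$|\Phi(p)-L_{p_0,\rho}(p)|\le C\rho\,T(p,\rho),\qquad T(p,\rho):=\sum_{j\ge-1}2^{-j}\alpha(p,2^{-j}\rho).\tag{12}$$
By (11), the sum of $T(p_0,\rho)^2$ over dyadic $\rho\le1$ is finite for almost every $p_0$.

**Covering the slices.** Fix $x=(p_0,f(p_0))\in K$ and a dyadic $\rho<r_0$. Add a constant to $L_{p_0,\rho}$ to obtain an affine map $L=(L^f,L^\psi)$ with $L(p_0)=\Phi(p_0)$. Let $V$ be the graph of $L^f$, and put
$$w=|\Phi-L|,\qquad W=|f-L^f|+\psi .$$
Since $\psi\ge0$ and $L^\psi$ is odd about $p_0$,
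$$W(p)\le2w(p)+w(2p_0-p).\tag{13}$$
For small $\kappa$, the function $W$ is $\frac1{100}$-Lipschitz. It vanishes at $p_0$.

Let $\rho/2<r\le\rho$, and let $\Sigma_r=V\cap S(x,r)$. For $z\in F\cap S(x,r)$, let $z^*$ be a nearest point of $\Sigma_r$. By (10),
$$|z-z^*|\le\sqrt2\operatorname{dist}(z,V)\le\sqrt2\,W(\pi z).$$
The Lipschitz bound on $W$ then gives
$$|z-z^*|\le2W(\pi z^*).\tag{14}$$

For small $\eta>0$ put $W_\eta=W\circ\pi+\eta$. By (14), the balls $B(y,3W_\eta(y))$ with $y\in\Sigma_r$ cover the slice. Choose a finite subcover, and then a disjoint subfamily whose threefold dilates still cover.

On each chosen ball we have $W_\eta\ge W_\eta(y)/2$, and the ball meets $\Sigma_r$ in measure at least $cW_\eta(y)^{d-1}$. So the sum of the $d$-th powers of the radii is at most $C\int_{\Sigma_r}W_\eta\,d\mathcal H^{d-1}$.

Let $\eta\to0$, and use (13) and the symmetry of $\Sigma_r$. We obtain
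$$\varepsilon(x,r)\le Cr^{-d}\int_{\Sigma_r}w\circ\pi\,d\mathcal H^{d-1}.$$
By the Cauchy–Schwarz inequality, polar coordinates in $V$, and (12) at $p=p_0$,
$$\int_{\rho/2}^\rho\varepsilon(x,r)^2\frac{dr}r\le C\rho^{-d-2}\int_{B(p_0,\rho)}w^2\le C\,T(p_0,\rho)^2 .$$
Summing over $\rho$ proves necessity for $\varepsilon$ in every dimension. It also proves necessity for $\varepsilon_\infty$ when $d=1$.

**The coefficient $\varepsilon_\infty$ for $d=2$.** By (12), (13) and (14),
$$\varepsilon_\infty(x,r)\le CT(p_0,\rho)+C\sup_{p\in\pi\Sigma_r}T(p,\rho).$$
Write $s_j=2^{-j}\rho$. By the Cauchy–Schwarz inequality and inclusion of balls,
$$T(p,\rho)^2\le C\sum_{j\ge-1}2^{-3j/2}\alpha(p,s_j)^2,\qquad\alpha(p,s)^2\le Cs^{-2}\int_{B(p,s)}\alpha(q,2s)^2\,dq .$$
A given $q$ lies within distance $s$ of $\pi\Sigma_r$ only for a set of radii of length $O(s)$. Hence
$$\int_{\rho/2}^\rho\sup_{p\in\pi\Sigma_r}T(p,\rho)^2\,\frac{dr}r\le C\sum_{j\ge-1}2^{-j/2}\rho^{-2}\int_{B(p_0,3\rho)}\alpha(q,2s_j)^2\,dq .$$
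By (11), the sum of the right side over dyadic $\rho<r_0$ is locally integrable in $p_0$. It is therefore finite almost everywhere. This completes the proof of Theorem A. ∎
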